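\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=3.2cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[CAT(0) uniformization of Busemann spaces]{CAT(0) uniformization of two-dimensional Busemann spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every Busemann convex space of topological dimension at most two carries a canonical CAT(0) metric. This metric is $\sqrt2$-biLipschitz equivalent to the given one and has the same unparametrized geodesics. We assume no manifold or polyhedral structure, no compactness and no extendability of geodesics, and the result also holds for consistent convex bicombings. This answers a question of Ivanov and Lytchak in dimension two. It follows that groups acting geometrically on two-dimensional Busemann spaces are CAT(0) groups, and that energy minimizing discs in such spaces are locally Lipschitz.
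\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background and statement of main result}
Nonpositive curvature has two classical meanings for geodesic metric spaces. One is the CAT(0) condition. The other goes back to Busemann \cite{Bus48}: a geodesic space is a \emph{Busemann space} if the distance between any two constant speed geodesics is a convex function of time. Strictly convex normed spaces show that the second notion is more general.

For smooth Finsler manifolds the difference is small. Ivanov and Lytchak \cite{IL19} proved that a smooth Finsler metric is locally Busemann if and only if it is affinely equivalent to a Riemannian metric of nonpositive curvature. They then asked \cite[Question 1]{IL19}:
\begin{quote}
\emph{Given a Busemann convex metric space, is there a CAT(0) space closely and naturally related to it?}
\end{quote}
They pointed out that the question is also of interest for spaces with a convex bicombing in the sense of Descombes and Lang \cite{DL15}, where convexity is required only for a distinguished family of geodesics. They also gave two examples, both two-dimensional, in which affine equivalence is impossible although there is a CAT(0) metric with the same unparametrized geodesics.

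Further examples come with a CAT(0) metric by construction, such as the $\ell^p$ cube complexes of \cite{HHP} and the Finsler cone surfaces of \cite{PS26}. For general Busemann spaces, a structure theory has been developed under the assumption that geodesics extend or that a measure contraction property holds, see \cite{And17,FG25,FG26,FT26,GC26}. To our knowledge, these works do not construct a CAT(0) metric.

Our choice of John's ellipse comes from the uniformization of metric surfaces by energy minimization, due to Lytchak and Wenger \cite{LW20}, Meier and Wenger \cite{MW21} and, for higher topology, Meier \cite{Mei22}. There, two-dimensionality takes the place of regularity assumptions. The minimizer selects a Riemannian structure on the surface, namely the one given by John's ellipses of its metric derivative. A two-dimensional space may branch everywhere, so no single surface parametrizes it. We apply the same selection to all Lipschitz surfaces in the space at once, and show that the resulting structures fit together to a CAT(0) metric.

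In this paper, convex bicombings are always consistent and reversible, see Section~\ref{sec:basic}. The geodesics of a Busemann space form such a bicombing. CAT(0) spaces are not required to be complete.

\begin{thm}\label{thm:main}
Let $(X,d)$ be a metric space with a convex bicombing $\sigma$, and suppose that every compact subset of $X$ has topological dimension at most $2$. Then there is a metric $d_0$ on $X$ with the following properties.
\begin{enumerate}
\item $(X,d_0)$ is a CAT(0) space and $d\le d_0\le\sqrt2\,d$.
\item Up to parametrization, the geodesics of $d_0$ are exactly those of $\sigma$.
\item Every isometry of $(X,d)$ that preserves $\sigma$ is an isometry of $(X,d_0)$.
\end{enumerate}
\end{thm}

In a Busemann space, (3) applies to all isometries. Hence a group acting geometrically on a two-dimensional Busemann space is a CAT(0) group, see Section~\ref{sec:appl}.

The examples in \cite{IL19} show that parametrizations cannot be preserved in (2). The constant $\sqrt2$ is optimal, as one sees by applying the CAT(0) quadrilateral inequality to the points $(\pm1,0)$, $(0,\pm1)$ of the $\ell^\infty$ plane. Some restriction on the dimension is needed as well. Every hyperbolic group acts geometrically on a proper finite-dimensional space with an invariant convex bicombing \cite{DL15}, while the preprint \cite{OAI26} constructs a hyperbolic group with no geometric CAT(0) action. We do not treat Busemann spaces of dimension three or more.

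\subsection{Proof of main theorem}
From now on $X$ and $\sigma$ are as in Theorem~\ref{thm:main}. The \emph{John norm} of a normed plane $(E,\|\cdot\|)$ is the Euclidean norm $|\cdot|$ whose unit ball is the ellipse of largest area in the unit ball of $E$. We write $\langle\cdot,\cdot\rangle$ for its inner product. John's theorem gives $\|\cdot\|\le|\cdot|\le\sqrt2\,\|\cdot\|$.

Let $\alpha\colon I\to X$ be a Lipschitz curve on a compact interval. A \emph{wing} of $\alpha$ is a Lipschitz map $u\colon I\times[0,1]\to X$ with $u(\cdot,0)=\alpha$. It is \emph{open} at an interior point $a$ of $I$ if $u$ is metrically differentiable at $(a,0)$ and the metric derivative is a norm. In this case the John norm assigns a length to the first basis vector $e_1$. The first step is to show that this length does not depend on the wing.

\begin{thm}\label{thm:wings}
Suppose that two wings of $\alpha$ are open at $a$. Then there is a linear isometry between their metric derivatives at $(a,0)$ which fixes $e_1$.
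\end{thm}

Choose countably many wings for which the set $O\subset I$ where at least one of them is open has the largest possible measure. The \emph{John speed} $|\alpha'|(a)$ is the common John norm of $e_1$ for $a\in O$, and the metric speed of $\alpha$ for $a\notin O$. Up to a null set, it does not depend on the choices, and $O$ contains the set where any given wing is open. We define
\[
d_0(x,y):=\int_0^1|\sigma_{xy}'|(t)\,dt .
\]
The John speed is compatible with restrictions and affine changes of parameter, see the end of Section~\ref{sec:wings}. Thus $d_0$ is symmetric and additive along the geodesics of $\sigma$. It satisfies $d\le d_0\le\sqrt2\,d$ and has property (3). The triangle inequality is not yet clear.

Next we write down the expected derivative of $d_0(p,\cdot)$. Let $\alpha=\sigma_{xy}$ with $x\ne y$ and let $p\in X$. By Lemma~\ref{lem:family}, the wing $(a,t)\mapsto\sigma_{\alpha(a)p}(t)$ is metrically differentiable at $(a,0)$ for almost every $a$. Suppose that $\alpha(a)\neq p$. Let $e$ and $v$ be the classes of $e_1$ and $e_2$ in the quotient of $\R^2$ by the kernel of the metric derivative. Both are non-zero, and we put
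\[
A^\alpha_p(a):=\begin{cases}\langle e,v\rangle/|v|&\text{if $e$ and $v$ are linearly independent,}\\
\sgn(c)\,|\alpha'|(a)&\text{if } v=ce.\end{cases}
\]
Then $|A^\alpha_p|\le|\alpha'|$ almost everywhere. If $p=\alpha(a_0)$, then $A^\alpha_p(a)=\sgn(a_0-a)|\alpha'|(a)$.

\begin{thm}\label{thm:mixed}
Let $\alpha,\beta\colon[0,1]\to X$ be non-constant geodesics of $\sigma$. On the set $\Omega:=\{(a,b):\alpha(a)\ne\beta(b)\}$ put
\[
A(a,b):=A^\alpha_{\beta(b)}(a),\qquad B(a,b):=A^\beta_{\alpha(a)}(b),\qquad \varrho(a,b):=d_0(\alpha(a),\beta(b)).
\]
For almost every $a$, the function $A(a,\cdot)$ is defined and locally Lipschitz on $\{b:(a,b)\in\Omega\}$. The same holds for $B(\cdot,b)$ for almost every $b$. Almost everywhere on $\Omega$ we have
\begin{equation}\label{eq:symm}
\partial_bA=\partial_aB
\end{equation}
and
\begin{equation}\label{eq:bound}
\varrho\,|\partial_bA|\le\sqrt{|\alpha'|^2-A^2}\,\sqrt{|\beta'|^2-B^2}.
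\end{equation}
\end{thm}

Integrating \eqref{eq:symm} over the chords of a closed polygon gives a first variation formula.

\begin{thm}\label{thm:first}
For $p\in X$ and $\alpha=\sigma_{xy}$ with $x\neq y$ we have
\[
d_0(p,y)-d_0(p,x)=-\int_0^1A_p^\alpha(a)\,da.
\]
\end{thm}

We now deduce Theorem~\ref{thm:main}. Since $|A_p^\alpha|\le|\alpha'|$, Theorem~\ref{thm:first} gives the triangle inequality for $d_0$. By additivity, each $\sigma_{xy}$ is a reparametrized $d_0$-geodesic.

Let $\alpha=\sigma_{xx'}$ and $\beta=\sigma_{yy'}$ be non-constant, and extend $\varrho$ and $\varrho A$ by zero outside $\Omega$. Theorem~\ref{thm:first} shows that for every $b$,
\[
\varrho(1,b)^2-\varrho(0,b)^2=-2\int_0^1(\varrho A)(a,b)\,da.
\]
For almost every $a$, the function $(\varrho A)(a,\cdot)$ is continuous, and it is locally Lipschitz away from at most one point. By Theorem~\ref{thm:first}, \eqref{eq:bound} and the Cauchy--Schwarz inequality,
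\[
|\partial_b(\varrho A)|=|\varrho\,\partial_bA-AB|\le|\alpha'|(a)\,|\beta'|(b)
\]
almost everywhere. Integrating in $b$ and then in $a$ gives
\begin{equation}\label{eq:BN}
d_0(x,y')^2+d_0(x',y)^2-d_0(x,y)^2-d_0(x',y')^2\le2\,d_0(x,x')\,d_0(y,y').
\end{equation}
This inequality is trivial if $x=x'$ or $y=y'$. By the theorem of Berg and Nikolaev \cite{BN08}, a geodesic space in which all quadruples satisfy \eqref{eq:BN} is CAT(0). Geodesics in a CAT(0) space are unique, which gives (2) and completes the proof of Theorem~\ref{thm:main}.

\medskip
Section~\ref{sec:prelim} contains definitions and a differentiability lemma. We prove Theorem~\ref{thm:wings} in Section~\ref{sec:wings}. Section~\ref{sec:jacobi} studies Jacobi fields, which are used in Section~\ref{sec:first} to prove Theorems~\ref{thm:mixed} and~\ref{thm:first}. Section~\ref{sec:appl} gives the consequences for groups and for energy minimizers.

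\section{Preliminaries}\label{sec:prelim}

\subsection{Basic definitions and notations}\label{sec:basic}
A \emph{convex bicombing} assigns to all $x,y\in X$ a constant speed geodesic $\sigma_{xy}\colon[0,1]\to X$ from $x$ to $y$, subject to three conditions:
\begin{itemize}
\item $\sigma_{yx}(t)=\sigma_{xy}(1-t)$;
\item $\sigma_{pq}(t)=\sigma_{xy}((1-t)r+ts)$ whenever $p=\sigma_{xy}(r)$ and $q=\sigma_{xy}(s)$;
\item $t\mapsto d(\sigma_{xy}(t),\sigma_{x'y'}(t))$ is convex for all $x,y,x',y'$.
\end{itemize}
In particular,
\begin{equation}\label{eq:conical}
d(\sigma_{xy}(t),\sigma_{x'y'}(t))\le(1-t)\,d(x,x')+t\,d(y,y').
\end{equation}
We denote the image of $\sigma_{xy}$ by $[x,y]$, and call affine reparametrizations of $\sigma_{xy}$ \emph{$\sigma$-geodesics}. By the second condition, the intersection of two segments $[x,y]$ and $[x',y']$ is empty or a segment. A curve which is locally a $\sigma$-geodesic is a $\sigma$-geodesic. Indeed, its distance from the $\sigma$-geodesic with the same endpoints is a locally convex function that vanishes at both ends.

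The John norm depends continuously on the norm and is preserved by linear isometries. Hence the group of linear isometries of a non-Euclidean normed plane is a closed subgroup of $O(2)$ not containing $SO(2)$, and so it is finite.

\subsection{Metric derivatives}
Let $U\subset\R^m$ be convex with non-empty interior. A map $u\colon U\to X$ is \emph{metrically differentiable} at $z\in U$ if there is a seminorm $s$ on $\R^m$, the \emph{metric derivative}, such that
\[
d(u(z'),u(z''))=s(z'-z'')+o(\|z'-z\|+\|z''-z\|),\qquad z',z''\in U.
\]
Boundary points of $U$ are allowed. By Kirchheim's theorem \cite{Kir94}, Lipschitz maps are metrically differentiable almost everywhere. The \emph{rank} of $s$ is the codimension of its kernel. The assumption on the dimension of $X$ is used only through the next lemma.

\begin{lem}\label{lem:rank}
If $u\colon U\to X$ is Lipschitz and has metric derivative $s$ at an interior point $z$, then $s$ has rank at most $2$.
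\end{lem}

\begin{proof}
Otherwise there is a three-dimensional subspace on which $s$ is a norm. Let $K$ be its closed unit ball. Given $\eps>0$, the map $w\mapsto u(z+rw)$ on $K$ has fibers of diameter less than $\eps$ once $r$ is small. For small $\eps$, Lebesgue's covering theorem shows that its compact image has dimension at least $3$.
\end{proof}

\subsection{Families of geodesics}
Convexity improves Kirchheim's theorem along almost every geodesic of a Lipschitz family. It is important that the endpoints are included.

\begin{lem}\label{lem:family}
Let $U\subset\R^m$ be bounded, open and convex, let $f,g\colon U\to X$ be Lipschitz, and put $\Gamma(z,t):=\sigma_{f(z)g(z)}(t)$. Then the following holds for almost every $z\in U$. The map $\Gamma$ has a metric derivative $N_t=N_{z,t}$ at $(z,t)$ for every $t\in[0,1]$. The seminorms $N_t$ have rank at most $2$ and depend continuously on $t$. For every $\xi\in\R^m$ and every affine function $c$, the function $t\mapsto N_t(\xi,c(t))$ is convex.
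\end{lem}

\begin{proof}
By \eqref{eq:conical}, $\Gamma$ is Lipschitz. For almost every $z$ it is therefore metrically differentiable at $(z,t)$ for a dense set of $t$. For $\xi,\xi'\in\R^m$ and affine functions $c,c'$ consider
\[
\phi_h(t):=h^{-1}d\big(\Gamma(z+h\xi,t+hc(t)),\,\Gamma(z+h\xi',t+hc'(t))\big),\qquad h>0.
\]
These functions are uniformly bounded and convex on their intervals of definition. As $h\to0$ they converge on a dense set, and hence locally uniformly on $(0,1)$. Since $\Gamma$ is Lipschitz, the convergence is uniform for bounded $\xi,\xi',c,c'$. Together with Lemma~\ref{lem:rank}, this proves all claims for $t\in(0,1)$.

Bounded convex functions have limits at the endpoints, so $N_0:=\lim_{t\to0}N_t$ exists, and it has rank at most $2$. It remains to show that $N_0$ is the metric derivative at $(z,0)$ for almost every $z$; the case $t=1$ is symmetric. Let $c,c'\ge0$ be constants and write $\zeta=(\xi,c)$, $\zeta'=(\xi',c')$. Convexity gives $\phi_h(0)\ge2\phi_h(t)-\phi_h(2t)$. Letting $h\to0$ and then $t\to0$ yields
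\[
\liminf_{h\to0}\phi_h(0)\ge N_0(\zeta-\zeta').
\]

For the opposite inequality, fix a norm on the continuous homogeneous functions on $\R^{m+1}$ and put $\delta_k(z):=\sup_{0<t<1/k}\|N_{z,t}-N_{z,0}\|$. These functions are bounded and tend to zero almost everywhere. We may assume that $z$ is a Lebesgue point of every $\delta_k$ and of $z'\mapsto N_{z',0}$. Then $(\xi,c)\mapsto N_{z+h\xi,hc}$ converges to the constant $N_{z,0}$ in $L^1_{\rm loc}(\R^m\times[0,\infty))$.

Translate the segment from $\zeta$ to $\zeta'$ by vectors in the upper half of the ball of radius $\eps$. For almost every translate, the distance between the images of its endpoints is at most the integral of the metric derivative along it. Averaging over the translates gives
\[
\limsup_{h\to0}\phi_h(0)\le N_0(\zeta-\zeta')+2\eps\operatorname{Lip}(\Gamma).
\]
Since $\eps$ is arbitrary, the lemma follows.
\end{proof}

\section{Consistency of John's ellipses}\label{sec:wings}

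In this section we prove Theorem~\ref{thm:wings}. Choose $h_n\to0$ and let $Y$ be an ultralimit of the pointed spaces $X_n:=(X,d/h_n,\alpha(a))$. By \eqref{eq:conical}, $\sigma$ induces a convex bicombing on $Y$, which we again denote by $\sigma$.

Let $\|\cdot\|_1$ and $\|\cdot\|_2$ be the metric derivatives of the two wings. The rescaled wings converge to isometric embeddings of $(\R\times[0,\infty),\|\cdot\|_i)$ into $Y$. We identify these half-planes with their images $H_1,H_2$. The two embeddings agree on $\R\times\{0\}$, and we call the image of this line the \emph{spine}.

\begin{lem}\label{lem:cover}
Let $P\subset Y$ be a compact convex subset of $H_1$ or $H_2$ with non-empty interior. If $H_1\cap H_2$ is the spine, we also allow $P$ to be the union of two half-discs, one in each $H_i$, with a common diameter on the spine. Let $\partial P$ be the boundary circle of the disc $P$. Then for all $q\in Y$ and $x\in P$ there is $y\in\partial P$ with $x\in[q,y]$.
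\end{lem}

\begin{proof}
In both cases $P=\iota(Q)$, where $Q\subset\R^2$ is a convex body and $\iota$ is an injective ultralimit of uniformly Lipschitz maps $Q\to X_n$. The set $K:=\bigcup_{y\in\partial P}[q,y]$ is compact. Suppose that $P\not\subset K$. Then there is an open disc $Q'\subset Q$ such that $\iota(Q')$ lies in one of the half-planes and is disjoint from $K$.

Extend the two coordinates of $(\iota|_{Q'})^{-1}$ to Lipschitz functions $F^1,F^2$ on $Y$. Let $F^3$ be the distance from the compact set $K\cup\iota(Q\setminus Q')$; it is positive on $\iota(Q')$. Put $F:=(F^1,F^2,F^3)$, and define $C\colon Q\times[0,1]\to Y$ by $C(z,t):=\sigma_{q\iota(z)}(t)$. On the boundary of $Q\times[0,1]$, the function $F^3\circ C$ vanishes outside $Q'\times\{1\}$. By Stokes' theorem,
\begin{equation}\label{eq:stokes}
\int_{Q\times[0,1]}\det D(F\circ C)=\int_{Q'}F^3\circ\iota>0.
\end{equation}

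On the other hand, $C$ is an ultralimit of uniformly Lipschitz maps $C_n$ into $X_n$. Let $\Lambda$ be a Lipschitz constant for all $F^i$ and define $F_n\colon X_n\to\R^3$ by
\[
F_n^i(y):=\min_{w\in Q\times[0,1]}\big(F^i(C(w))+\Lambda\,d_{X_n}(y,C_n(w))\big).
\]
The maps $F_n\circ C_n$ are uniformly Lipschitz, and a subsequence converges uniformly to $F\circ C$. Their Jacobians vanish almost everywhere by Lemma~\ref{lem:rank}. By the weak continuity of Jacobians, this contradicts \eqref{eq:stokes}.
\end{proof}

The next lemma should be compared with the uniqueness theorems for bicombings on convex sets in \cite{BM19}. Here we do not know in advance that $\sigma$-geodesics stay in $H_i$.

\begin{lem}\label{lem:straight}
Affine segments in $H_i$ are $\sigma$-geodesics.
\end{lem}

\begin{proof}
Let $K$ be a closed ball of the norm $\|\cdot\|_i$ which is contained in $H_i$, and take its center $q$ as the origin. Fix $t\in(0,1]$. For $x\in K\setminus\{0\}$, apply Lemma~\ref{lem:cover} to the ball of radius $\|x\|_i$ and the point $tx$. This gives $\psi_t(x)\in K$ with $\|\psi_t(x)\|_i=\|x\|_i$ and $\sigma_{q\psi_t(x)}(t)=tx$. Put $\psi_t(0):=0$.

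By \eqref{eq:conical}, $\psi_t$ does not decrease distances. A self-map of a compact metric space with this property is a surjective isometry \cite[Section 1.6]{BBI01}. Isometries between convex bodies in normed spaces are affine \cite{Man72}, so $R_t:=\psi_t^{-1}$ is a linear isometry. We obtain
\[
\sigma_{qy}(t)=tR_ty\qquad\text{for all }y\in K.
\]
In particular $\sigma_{qy}$ is a geodesic in $H_i$, and so it is affine if the norm is Euclidean. Otherwise $R_t$ is a continuous path in a finite group with $R_1=\operatorname{id}$, and again $\sigma_{qy}(t)=ty$. Thus affine segments in the interior of $H_i$ are locally $\sigma$-geodesics, and hence $\sigma$-geodesics. The general case follows by continuity.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wings}]
Suppose first that $H_1$ and $H_2$ have a common point $x$ outside the spine. By Lemma~\ref{lem:straight}, they share the segments from $x$ to all points of the spine, with their affine parametrizations. On a triangle with apex $x$ and base on the spine, the change of coordinates is therefore an affine isometry fixing the base. Its linear part is the required map.

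Now suppose that $H_1\cap H_2$ is the spine. For $k\in\Z$ let $x_k:=ke_1$ and $q_k:=x_k+e_2\in H_2$. Lemma~\ref{lem:cover}, applied to two half-discs centered at $x_k$, gives a point $y_k\ne x_k$ in $H_1\cup H_2$ with $x_k\in[q_k,y_k]$. By Lemma~\ref{lem:straight}, $y_k\notin H_2$. Hence there is $w_k\in\R^2$ with $\|w_k\|_1=\|e_2\|_2$ such that
\[
\gamma_k(t):=\begin{cases}x_k+te_2\in H_2,&t\ge0,\\ x_k+tw_k\in H_1,&t\le0,\end{cases}
\]
is locally a $\sigma$-geodesic. It is then a $\sigma$-geodesic on every compact interval.

We conclude as in the flat strip theorem, compare \cite{DL16}. Let $k\ne l$, $c\in\R$ and $s:=c(k-l)$. The function $\phi(t):=d(\gamma_k(t+s),\gamma_l(t))$ is convex on $\R$, and
\[
\phi(t)=\begin{cases}|k-l|\,\|e_1+ce_2\|_2,&t\ge|s|,\\ \|(k-l)(e_1+cw_k)+t(w_k-w_l)\|_1,&t\le-|s|.\end{cases}
\]
Its asymptotic slopes show that $\phi$ is Lipschitz with constant $\|w_k-w_l\|_1$. Comparing its values at $|s|$ and $-|s|$ gives
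\[
\big|\,\|e_1+ce_2\|_2-\|e_1+cw_k\|_1\big|\le3|c|\,\|w_k-w_l\|_1.
\]
A subsequence of $(w_k)$ converges to some $w$, and then $\|e_1+ce_2\|_2=\|e_1+cw\|_1$ for all $c$. So the linear map with $e_1\mapsto e_1$ and $e_2\mapsto w$ is an isometry.
\end{proof}

We also record that the John speed is local. If $u$ is a wing of $\alpha|_J$ for a subinterval $J$, define a wing of $\alpha$ by $u(a,\min\{t,\dist(a,\partial J)\})$ for $a\in J$ and by $\alpha(a)$ for $a\notin J$. It agrees with $u$ near $(a,0)$ for every interior point $a$ of $J$. Hence $\alpha$ and $\alpha|_J$ have the same John speed almost everywhere on $J$. Under an affine change of parameter, the John speed is multiplied by the absolute value of the slope.

\section{Jacobi fields}\label{sec:jacobi}

Let $\alpha$ and $\beta$ be as in Theorem~\ref{thm:mixed} and put $\Gamma(a,b,t):=\sigma_{\alpha(a)\beta(b)}(t)$. We call $(a,b)\in\Omega$ \emph{regular} if the conclusion of Lemma~\ref{lem:family} holds there. Almost every pair is regular, and we fix one in this section.

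Let $L:=d(\alpha(a),\beta(b))$ and $E_t:=\R^3/\ker N_t$. We write $\partial_a,\partial_b,T$ for the coordinate vectors of $\R^3$ and for their classes in $E_t$. Then $N_t(T)=L$, and $N_t(\partial_b)\le t\operatorname{Lip}(\beta)$ by \eqref{eq:conical}. For $|r|<L$ and $\xi\in\R^2$ put
\[
n^r_t(\xi):=\min_{c\in\R}\big(N_t(\xi,c)-rc\big),\qquad n_t:=n_t^0.
\]
These functions are continuous in $t$. They are also convex in $t$: given minimizers at two times, interpolate affinely between them and apply Lemma~\ref{lem:family}.

The number $n_t(\xi)$ is the distance of $\xi$ from the line $\R T$ in $E_t$. Thus $n_t$ is a seminorm of rank at most one. The set $Z:=\{t\in[0,1]:n_t=0\}$ is a closed interval, possibly empty, and $\dim E_t=2$ exactly when $t\notin Z$. On each component of $[0,1]\setminus Z$ choose a continuous family of linear forms $j_t$ on $\R^2$ with $n_t=|j_t|$. For linear forms $\ell,m$ write $\ell\wedge m:=\ell(\partial_a)m(\partial_b)-\ell(\partial_b)m(\partial_a)$.

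\begin{lem}\label{lem:ode}
Let $J\subset(0,1)\setminus Z$ be an open interval and let $(\ell_t)_{t\in J}$ be linear forms on $\R^2$. Suppose that for each $\xi$, the function $t\mapsto\ell_t(\xi)$ is convex on every interval on which $j_t(\xi)>0$. Then $\ell$ is locally Lipschitz and $\ell''=j\,\nu$ for a Radon measure $\nu$ on $J$.
\end{lem}

\begin{proof}
Near any point of $J$ there is a basis of $\R^2$ on which $j_t$ is positive. Hence $\ell$ is locally Lipschitz and $\ell''$ is a vector-valued measure. Write $\ell''=\theta\,|\ell''|$. For $|\ell''|$-almost every $t$ we have $\theta_t(\xi)\ge0$ for all rational $\xi$ with $j_t(\xi)>0$. This forces $\theta_t$ to be a multiple of $j_t$.
\end{proof}

Part (2) of the next proposition is a non-smooth counterpart of the observation in \cite{IL19} that Busemann convexity makes linear parallel transport isometric.

\begin{prop}\label{prop:jacobi}
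There is a number $W=W(a,b)$ with the following properties.
\begin{enumerate}
\item $j$ is locally Lipschitz on $(0,1)\setminus Z$, and $j\wedge j'=W$ almost everywhere there. If $Z\ne\emptyset$, then $W=0$.
\item If $W\ne0$, then for all $t,t'\in[0,1]$ there is a linear isometry $E_t\to E_{t'}$ with $T\mapsto T$. In this case $\varrho(a,b)$ equals the John norm $|T|$.
\end{enumerate}
\end{prop}

\begin{proof}
Lemma~\ref{lem:ode} applies to $\ell=j$ and gives $(j\wedge j')'=j\wedge j''=0$. So $j\wedge j'$ is constant on each component of $(0,1)\setminus Z$. If $Z$ is empty, let $W$ be this constant. Otherwise put $W:=0$, and note that each component has an endpoint $t_0\in Z$. The functions $n_t(\xi)$ are convex, non-negative and vanish at $t_0$, so their slopes are bounded near $t_0$. Thus $j'$ stays bounded and $j_t\to0$ as $t\to t_0$, and the constant is zero. This proves (1).

Suppose that $W\neq0$, so that $Z=\emptyset$. The dual unit ball
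\[
S_t:=\{(\ell,r):\ell(\xi)+rc\le N_t(\xi,c)\text{ for all }\xi,c\}
\]
is a symmetric convex body in the plane $E_t^*\subset(\R^3)^*$. For $|r|<L$, its slice at height $r$ has support function $n^r_t$. The slice at height $0$ is $[-j_t,j_t]$, so all slices are segments parallel to $j_t$. Let $\ell^r_t$ be the endpoint of the slice at height $r$ in the direction of $j_t$.

If $j_t(\xi)>0$, then $\ell_t^r(\xi)=n_t^r(\xi)$. Hence Lemma~\ref{lem:ode} applies to each $\ell^r$. Since $S_t$ is planar, there is a function $g^r$ with
\[
\ell_t:=\ell^r_t-\tfrac{2r}{L}\,\ell_t^{L/2}=g^r(t)\,j_t ,
\]
and $g^r$ is locally Lipschitz on $(0,1)$. Both $\ell$ and $\ell''$ are multiples of $j$. Therefore $\ell\wedge\ell'=(g^r)^2\,W$ is constant, and so $g^r$ is constant.

For $t,t'\in(0,1)$, consider the linear map $E_{t'}^*\to E_t^*$ given by
\[
(j_{t'},0)\mapsto(j_t,0),\qquad(\ell_{t'}^{L/2},L/2)\mapsto(\ell_t^{L/2},L/2).
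\]
It preserves heights and sends $(\ell^r_{t'},r)$ to $(\ell^r_t,r)$ for all $|r|<L$. By symmetry it maps $S_{t'}$ onto $S_t$. Its transpose is an isometry $E_t\to E_{t'}$ fixing $T$. As $E_0$ and $E_1$ are two-dimensional and $N_t$ is continuous, the statement extends to the endpoints by compactness.

Finally, for small $\eps$ and $\xi\in\{\partial_a,\partial_b\}$, the map $(t,s)\mapsto\Gamma((a,b)+\eps s\xi,t)$ is a wing of the geodesic $\Gamma(a,b,\cdot)$. It is open wherever $n_t(\xi)\ne0$. At each $t\in(0,1)$ one of these two wings is open. So the geodesic has John speed $|T|$ almost everywhere.
\end{proof}

For $t\notin Z$, let $|T|_t$ be the John norm of $T$ in $E_t$. Let $\kappa_t\in[1,\sqrt2]$ be the number for which the John distance of $\xi$ from $\R T$ in $E_t$ equals $\kappa_tn_t(\xi)$. If $W\ne0$, then $|T|_t$ and $\kappa_t$ do not depend on $t$.

\section{First variation}\label{sec:first}

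We keep the notation of Section~\ref{sec:jacobi}. The main task is to express $\partial_bA$ through the Wronskian $W$. This requires exchanging the derivative in $b$ with the blow-up at $\alpha(a)$.

\begin{proof}[Proof of Theorem~\ref{thm:mixed}]
For almost every $a$, the wing $\Gamma(\cdot,b,\cdot)$ is metrically differentiable at $(a,0)$ for a dense set of $b$. By \eqref{eq:conical},
\begin{equation}\label{eq:lipb}
d(\Gamma(a',b,t),\Gamma(a',b',t))\le t\operatorname{Lip}(\beta)|b-b'|.
\end{equation}
So for such $a$ the metric derivative $M_{a,b}$ exists for every $b$, and $M_{a,b}(\xi,\tau)$ is locally Lipschitz in $(b,\xi,\tau)$. Let $R\subset\Omega$ be the set of pairs for which $M_{a,b}$ is a norm. Its slices $R_a$ are relatively open in $[0,1]$. A non-empty slice contains a rational $b$. By Theorem~\ref{thm:wings} it follows that, for almost every $a$, the John norm of $e_1$ with respect to $M_{a,b}$ is $|\alpha'|(a)$ for all $b\in R_a$.

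\medskip
\emph{Step 1: The kernel of $N_t$ near $t=0$.} Let $(a,b)\in R$ be regular. Then $M_{a,b}(\xi,\tau)=N_0(\xi\partial_a+\tau T)$. For small $t$ the vectors $\partial_a,T$ form a basis of $E_t$, and we write
\begin{equation}\label{eq:kernel}
\partial_b=x_t\,\partial_a+y_t\,T\quad\text{in }E_t.
\end{equation}
The coefficients are continuous in $t$ and of order $O(t)$. Since $x_t=j_t(\partial_b)/j_t(\partial_a)$, Proposition~\ref{prop:jacobi} gives $x_t'=W/n_t(\partial_a)^2$. Hence
\begin{equation}\label{eq:lambda}
\lambda:=\lim_{t\to0}\frac{x_t}t=\frac{W}{n_0(\partial_a)^2}.
\end{equation}

For each $c\in\R$, the function $N_t(\partial_b-ctT)$ is convex and vanishes at $t=0$, so its quotient by $t$ has a limit as $t\to 0$. If $\mu$ is an accumulation point of $y_t/t$, this limit is $M_{a,b}(\lambda,\mu-c)$. A function of $c$ that tends to infinity is not periodic, so there is only one accumulation point. Thus $\mu:=\lim_{t\to0}y_t/t$ exists. Taking $c=0$ shows that $M_{a,b}(\lambda,\mu)\le\operatorname{Lip}(\beta)$, so $\lambda$ and $\mu$ are locally bounded on $R_a$.

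Convexity also gives $|\lambda|\,n_0(\partial_a)=\lim_{t\to0} n_t(\partial_b)/t\le n_1(\partial_b)$, that is,
\begin{equation}\label{eq:W}
|W|\le n_0(\partial_a)\,n_1(\partial_b).
\end{equation}

\emph{Step 2: A transport equation.} For $\tau>0$ put
\[
G_h(a,b,\xi,\tau):=h^{-1}d\big(\alpha(a),\Gamma(a+h\xi,b,h\tau)\big).
\]
By \eqref{eq:lipb}, these functions are Lipschitz in $(b,\xi,\tau)$ on bounded sets, uniformly in $a$ and $h$. As $h\to0$ they converge almost everywhere to $M:=M_{a,b}(\xi,\tau)$. Hence their partial derivatives in $b,\xi,\tau$ converge weakly-$*$ in $L^\infty_{\rm loc}$ to those of $M$.

By Egorov's theorem, $R$ is covered up to a null set by countably many sets $R'$ of regular pairs on which $x_t/t$ and $y_t/t$ are defined for a common range of $t$, are bounded, and converge uniformly. A Lipschitz function of $\Gamma$ has derivative zero in the direction of $\ker N_t$. So for bounded $\tau$ and small $h$, \eqref{eq:kernel} gives
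\[
\mathbf 1_{R'}\,\partial_bG_h=\mathbf 1_{R'}\frac{x_{h\tau}}h\,\partial_\xi G_h+\mathbf 1_{R'}\frac{y_{h\tau}}h\,\partial_\tau G_h
\]
almost everywhere, where $\mathbf 1_{R'}$, $x_{h\tau}$ and $y_{h\tau}$ are evaluated at $(a+h\xi,b)$. Translations are continuous in $L^1$, so the three coefficients converge in $L^1_{\rm loc}$ to $\mathbf 1_{R'}$, $\mathbf 1_{R'}\tau\lambda$ and $\mathbf 1_{R'}\tau\mu$, evaluated at $(a,b)$. Passing to the limit, we obtain
\begin{equation}\label{eq:transport}
\partial_bM=\tau\,(\lambda\,\partial_\xi M+\mu\,\partial_\tau M)
\end{equation}
almost everywhere on $R\times\{\tau>0\}$.

\medskip
\emph{Step 3: The derivative of $A$.} Fix $a$ outside a suitable null set, a component $J$ of $R_a$, and $b_0\in J$. Let $v\colon J\to\R^2$ solve
\[
v'=\lambda e_1+\mu v,\qquad v(b_0)=e_2.
\]
Its second coordinate stays positive, so $(b,\xi,\tau)\mapsto(b,\xi e_1+\tau v(b))$ is a locally biLipschitz change of coordinates on $J\times\{\tau>0\}$. In the new coordinates, \eqref{eq:transport} says that $M$ does not depend on $b$. Therefore
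\[
M_{a,b}(\xi,\tau)=M_{a,b_0}(\xi e_1+\tau v(b)),\qquad b\in J.
\]
It follows that $A(a,b)=\langle e_1,v(b)\rangle/|v(b)|$, where the John inner product is the fixed one of $M_{a,b_0}$. Differentiating gives $\partial_bA=\lambda(|\alpha'|^2-A^2)/|v|$. At a regular pair we have $|v|=|T|_0$ and
\begin{equation}\label{eq:perp}
\sqrt{|\alpha'|^2-A^2}=\kappa_0\,n_0(\partial_a),
\end{equation}
because both sides are the John distance of $\partial_a$ from $\R T$ in $E_0$. With \eqref{eq:lambda} we obtain
\begin{equation}\label{eq:dA}
\partial_bA=\frac{\kappa_0^2\,W}{|T|_0}\qquad\text{almost everywhere on }R.
\end{equation}
By \eqref{eq:W}, this is at most $2\operatorname{L}^{-1}\operatorname{Lip}(\alpha)\operatorname{Lip}(\beta)$ in absolute value, where $\operatorname{L}=d(\alpha(a),\beta(b))$.

Now let $(a,b_0)\in\Omega\setminus R$. Then $M_{a,b_0}(e_2-ce_1)=0$ for some $c\neq0$, and $M_{a,b}(e_2-ce_1)\to0$ as $b\to b_0$. For $b\in R_a$, the John norm of $e_2-ce_1$ tends to zero as well, while the John norm of $e_1$ is always $|\alpha'|(a)$. For nearby $b\notin R_a$, the sign in the definition of $A$ is that of $c$. In both cases $A(a,b)\to\sgn(c)|\alpha'|(a)=A(a,b_0)$.

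So $A(a,\cdot)$ is continuous, and its restriction to the complement of $R_a$ is locally constant. Together with the bound on each component of $R_a$, this shows that $A(a,\cdot)$ is locally Lipschitz and that $\partial_bA=0$ almost everywhere on $\Omega\setminus R$. At regular pairs outside $R$ we have $0\in Z$, and hence $W=0$.

\medskip
\emph{Step 4: Symmetry.} Interchange $\alpha$ and $\beta$ and replace $t$ by $1-t$. Each of these two operations changes the sign of $j\wedge j'$, so $W$ is unchanged. The previous steps therefore apply to $B$ with the same $W$. Almost everywhere on $\{W=0\}$, both $\partial_bA$ and $\partial_aB$ vanish. Almost everywhere on $\{W\ne0\}$, \eqref{eq:dA} and Proposition~\ref{prop:jacobi} give
\[
\partial_bA=\frac{\kappa_0^2W}{|T|_0}=\frac{\kappa_1^2W}{|T|_1}=\partial_aB.
\]
On this set we also have $\varrho=|T|_0$, so \eqref{eq:W} gives
\[
\varrho\,|\partial_bA|=\kappa_0\kappa_1|W|\le\kappa_0n_0(\partial_a)\cdot\kappa_1n_1(\partial_b).
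\]
By \eqref{eq:perp} and its analogue for $B$, this is \eqref{eq:bound}.
\end{proof}

The following double counting is modelled on Crofton's formula, which recovers the length of a convex curve from the measure of its chords.

\begin{proof}[Proof of Theorem~\ref{thm:first}]
A \emph{polygon} is a finite concatenation of non-constant $\sigma$-geodesics. We define $A_p^\alpha$ for polygons side by side. The integral $\int A^\alpha_p$ is unchanged by subdivisions and by increasing affine reparametrizations of the sides, and it changes sign when $\alpha$ is reversed. Theorem~\ref{thm:mixed} extends to pairs of polygons. By \eqref{eq:bound}, $\partial_bA$ is essentially bounded on compact subsets of $\Omega$. We claim that
\begin{equation}\label{eq:closed}
\int A_p^\alpha=0\qquad\text{for every closed polygon $\alpha$ and every $p\in X$.}
\end{equation}

Suppose first that $\alpha$ is simple and passes through $p$. Parametrize it on $[0,1]$ with $\alpha(0)=\alpha(1)=p$, and put $\Lambda:=\int_0^1|\alpha'|$. Take $\beta=\alpha$, so that $B(a,b)=A(b,a)$, and integrate over the compact set
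\[
Q_\eps:=\{(a,b)\in[0,1]^2:\eps\le b-a\le1-\eps\}\subset\Omega.
\]
For almost every $a$ at distance more than $\eps$ from the vertices we have $A(a,a\pm\eps)=\pm|\alpha'|(a)$. Since $A$ is bounded, letting $\eps\to0$ gives
\begin{align*}
\int_{Q_\eps}\partial_bA&=\int_0^{1-\eps}\big(A(a,\min\{1,a+1-\eps\})-A(a,a+\eps)\big)\,da\ \to\ \int A_p^\alpha-\Lambda,\\
\int_{Q_\eps}\partial_aB&=\int_\eps^1\big(A(b,b-\eps)-A(b,\max\{0,b-1+\eps\})\big)\,db\ \to\ -\Lambda-\int A_p^\alpha.
\end{align*}
The two limits agree by \eqref{eq:symm}, so \eqref{eq:closed} holds in this case.

Next let $\alpha$ be simple and suppose that $p$ does not lie on it. Let $\beta$ be the $\sigma$-geodesic from $p$ to a nearest point of $\alpha$. For $b_1<1$, \eqref{eq:symm} gives
\[
\int_0^1\big(A(a,b_1)-A(a,0)\big)\,da=\int_0^{b_1}\big(B(1,b)-B(0,b)\big)\,db=0,
\]
because $\alpha(0)=\alpha(1)$. For almost every $a$, the function $A(a,\cdot)$ is continuous at $1$. Letting $b_1\to1$, we obtain \eqref{eq:closed} from dominated convergence and the first case.

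Finally, two segments have connected intersection, so the image of any closed polygon is a finite graph whose edges are segments. As a $1$-cycle in this graph, the polygon is a sum of simple closed polygons. This proves \eqref{eq:closed}.

Apply \eqref{eq:closed} to the triangle with consecutive vertices $p,x,y$, omitting a constant side if there is one. The side from $p$ to $x$ contributes $-d_0(p,x)$, and the side from $y$ to $p$ contributes $d_0(p,y)$. This is the asserted formula.
\end{proof}

\section{Applications}\label{sec:appl}

We begin with the consequences of the invariance of $d_0$. An action is \emph{geometric} if it is proper, cocompact and by isometries.

\begin{cor}\label{cor:groups}
Suppose that a group acts geometrically on a proper metric space of topological dimension at most $2$ which is a Busemann space or is injective. Then the same action is geometric for a proper CAT(0) metric on this space.
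\end{cor}

\begin{proof}
A Busemann space has exactly one convex bicombing. So does a proper injective space of finite dimension \cite{DL15}. In both cases the bicombing is preserved by all isometries, so the group acts by isometries of $d_0$. Properness and cocompactness are unaffected by a biLipschitz change of metric.
\end{proof}

\begin{cor}
Every compact geodesic space of topological dimension at most $2$ which is locally a Busemann space is $\sqrt2$-biLipschitz homeomorphic to a locally CAT(0) space.
\end{cor}

\begin{proof}
The universal cover is a Busemann space by the Cartan--Hadamard theorem of \cite{AB90}, and its compact subsets have dimension at most $2$. Its metric $d_0$ is invariant under deck transformations and descends to the quotient.
\end{proof}

Only the pointwise outcome of energy minimization, John's ellipse, entered the construction of $d_0$. We close by showing that $d_0$ is indeed the metric selected by the minimizers. Let $D$ be the open unit disc and $N^{1,2}(D,X)$ the space of Sobolev maps. We refer to \cite[Section 2.3]{Mei22} for approximate metric derivatives, the Reshetnyak energy $E_+^2$ and the inscribed Riemannian area $\Area_{\mu^i}$. Lytchak and Stadler \cite{LS26} have used conformal parametrizations to obtain lower curvature bounds on metric surfaces.

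\begin{prop}\label{prop:md}
Let $X$ be as in Theorem~\ref{thm:main} and complete, and let $u\in N^{1,2}(D,X)$. At almost every point where the approximate metric derivative of $u$ with respect to $d$ is a norm, its John norm is the approximate metric derivative with respect to $d_0$.
\end{prop}

\begin{proof}
Up to a null set, $D$ is a countable union of measurable sets on which $u$ is Lipschitz. Lipschitz maps from subsets of $\R^2$ to complete CAT(0) spaces extend to $\R^2$ \cite{LS97}. By passing to density points, we may thus assume that $u$ is Lipschitz.

Let $Q$ be a countable dense subset of $u(D)$, and put $f_q:=d_0(q,u(\cdot))$ for $q\in Q$. At almost every $z$, the metric derivative $s_0$ of $u$ with respect to the CAT(0) metric $d_0$ comes from a possibly degenerate inner product \cite[Section 11]{LW17a}. Moreover, all $f_q$ are differentiable at $z$, and $s_0(w)=\sup_{q}|Df_q(z)w|$ for all $w\in\R^2$, see \cite[Section 3]{AK00}. We may also assume that the conclusion of Lemma~\ref{lem:family} holds at $z$ for each of the families $\sigma_{u(\cdot)q}$.

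Suppose that the metric derivative at $z$ with respect to $d$ is a norm. Then $u(z)\notin Q$, since all $f_q$ are differentiable at $z$. Fix $q\in Q$ and let $\gamma:=\sigma_{u(z)q}$. Because $N_0$ has rank at most $2$, there is $v_q\neq0$ with
\[
d(\gamma(t),u(z+tv_q))=o(t).
\]
Moving $z$ in a direction independent of $v_q$ gives a wing of $\gamma$ which is open for small $t$. By the continuity of $N_t$, the John speed of $\gamma$ has essential limit $|v_q|$ as $t\to0$. Hence $s_0(v_q)=|v_q|$. The additivity of $d_0$ along $\gamma$ gives $Df_q(z)v_q=-s_0(v_q)$.

Thus $Df_q(z)$ is the $s_0$-unit covector dual to the direction of $-v_q$. The formula for $s_0$ as a supremum now shows that the lines $\R v_q$ are dense. The two norms $s_0$ and $|\cdot|$ agree on these lines, and so they are equal.
\end{proof}

In particular, $\Area_{\mu^i}(u)$ is the Hausdorff area of $u$ with respect to $d_0$, and $u$ is infinitesimally isotropic for $d$ if and only if it is weakly conformal for $d_0$.

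\begin{cor}
Let $X$ be as in Theorem~\ref{thm:main} and proper. Suppose that $u$ minimizes $E_+^2$, computed with $d$, among the maps in $N^{1,2}(D,X)$ whose trace is a weakly monotone parametrization of a given Jordan curve. Then $u$ is weakly conformal and harmonic as a map to $(X,d_0)$. In particular, it has a locally Lipschitz representative.
\end{cor}

\begin{proof}
Such a minimizer is infinitesimally isotropic and minimizes $\Area_{\mu^i}$ in the same class \cite{LW17b}. By Proposition~\ref{prop:md}, it is weakly conformal and area minimizing for $d_0$. For maps to a CAT(0) space, the suitably normalized Korevaar--Schoen energy is at least the area, with equality for weakly conformal maps \cite[Section 11]{LW17a}. So $u$ minimizes this energy among maps with the same trace. Such maps into complete CAT(0) spaces are locally Lipschitz \cite{KS93}.
\end{proof}

\end{document}
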